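# The dimension of limit sets and stationary measures on flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hausdorff dimension of the limit set of a Zariski dense Θ-Anosov subgroup equals its affinity exponent, for every real semisimple Lie group and every Θ. We also compute the dimension of the directional limit sets, in all interior directions, for every Zariski dense discrete subgroup of a simple Lie group and for self-joinings of any rank. This answers a question of Kim, Minsky and Oh. Both results rest on a third: the stationary measure of a finitely supported, Zariski dense, exponentially separated random walk has the Lyapunov dimension on every flag variety.

## 1. Introduction

### 1.1. Results

Let $G$ be a connected semisimple real Lie group with trivial centre and no compact factors, viewed as a matrix group through $\operatorname{Ad}$. Fix a maximal compact subgroup $K$, with fixed point $o$ in the symmetric space. Fix a Cartan subspace $\mathfrak a$ and a closed chamber $\mathfrak a^+$, and let $\kappa:G\to\mathfrak a^+$ be the Cartan projection. Let $\Sigma$ be the set of positive restricted roots, $d_\alpha$ their multiplicities, and $\Pi$ the set of simple roots.

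For nonempty $\Theta\subset\Pi$, let $\Sigma_\Theta$ consist of the positive roots involving some element of $\Theta$. The flag variety $\mathcal F_\Theta=G/P_\Theta$ has dimension $\sum_{\alpha\in\Sigma_\Theta}d_\alpha$. All dimensions below refer to a **Riemannian** metric on $\mathcal F_\Theta$.

For $u\in\mathfrak a^+$, $0\le s\le\dim\mathcal F_\Theta$ and $h\ge0$, put
$$\varphi_s(u)=\min\Big\{\sum_{\alpha\in\Sigma_\Theta}s_\alpha\alpha(u):0\le s_\alpha\le d_\alpha,\ \sum s_\alpha=s\Big\},\qquad D_\Theta(h,u)=\max\{s:\varphi_s(u)\le h\}.$$
For $u\in\operatorname{int}\mathfrak a^+$, order $\Sigma_\Theta=\{\alpha_1,\dots,\alpha_r\}$ so that $t_j=\alpha_j(u)$ is nondecreasing. Set $t_{r+1}=\infty$ and $\chi_j=\sum_{i\le j}d_{\alpha_i}t_i$. Then
$$D_\Theta(h,u)=\sum_{j=1}^r\min(h,\chi_j)\Big(\frac1{t_j}-\frac1{t_{j+1}}\Big)=\inf_{t>0}\frac{h+\sum_jd_{\alpha_j}(t-t_j)_+}{t}.\tag{1}$$

Let $\Gamma<G$ be discrete and Zariski dense, with limit cone $\mathcal L$ and growth indicator $\psi_\Gamma$. The cone is convex with nonempty interior [B]. The function $\psi_\Gamma$ is concave, finite on $\mathcal L$, and positive on its interior [Q]. We use the following objects.

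* The *directional limit set* $\Lambda_\Theta(u)$ consists of the $kP_\Theta$, $k\in K$, with $\liminf_{t\to\infty}d(ke^{tu}o,\Gamma o)<\infty$.
* The *conical limit set* $\Lambda^{\rm con}_\Theta$ consists of the points that lie, for some $R$, in the shadow $\{kP_\Theta:d(ke^{\mathfrak a^+}o,\gamma o)\le R\}$ for infinitely many $\gamma\in\Gamma$.
* The *affinity exponent* is $s_\Theta(\Gamma)=\sup\{s\le\dim\mathcal F_\Theta:\sum_{\gamma\in\Gamma}e^{-\varphi_s(\kappa(\gamma))}=\infty\}$.

**Theorem A.** *Let $\Gamma<G$ be Zariski dense, and suppose that its projection to each simple factor is injective with discrete image. (For simple $G$, this just says that $\Gamma$ is discrete.)*

1. *For every $u\in\operatorname{int}\mathcal L$, $\ \dim_H\Lambda_\Theta(u)=D_\Theta(\psi_\Gamma(u),u)$.*
2. *If every $\alpha\in\Theta$ is positive on $\mathcal L\setminus\{0\}$, then*
$$\dim_H\Lambda^{\rm con}_\Theta=s_\Theta(\Gamma)=\sup_{u\in\operatorname{int}\mathcal L}\dim_H\Lambda_\Theta(u).$$

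**Corollary.**

(a) *The limit set in $\mathcal F_\Theta$ of every Zariski dense $\Theta$-Anosov subgroup $\Gamma<G$ has Hausdorff dimension $s_\Theta(\Gamma)$.*

(b) *Let $\Gamma<\prod_{i=1}^k\mathrm{SO}^\circ(n_i,1)$ be a Zariski dense self-joining of discrete faithful representations. For every $k$ and every $u\in\operatorname{int}\mathcal L$,*
$$\dim_H\Lambda_\Pi(u)=\psi_\Gamma(u)/\min_iu_i.$$

A finitely supported probability measure $\mu$ on $G$ is *exponentially separated* if, for some $C$ and all $n$, distinct elements of $\operatorname{supp}\mu^{*n}$ are at distance at least $e^{-Cn}$ in every simple factor. This holds if $\mu$ is supported on a group as in Theorem A. It also holds if $G$ is simple and the matrices have algebraic entries. Write $h=\lim H(\mu^{*n})/n$ for the random walk entropy and $\lambda$ for the Lyapunov vector.

**Theorem B.** *Let $\mu$ be finitely supported and exponentially separated, with support generating a Zariski dense semigroup. For every $\Theta$, the stationary measure $\nu_\Theta$ on $\mathcal F_\Theta$ is exact dimensional, and*
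$$\dim\nu_\Theta=D_\Theta(h,\lambda).$$
*Its Furstenberg entropy is $\min\big(h,\sum_{\alpha\in\Sigma_\Theta}d_\alpha\alpha(\lambda)\big)$.*

### 1.2. Previous results

For self-joinings of convex cocompact groups, Kim, Minsky and Oh [KMO] proved the upper bound in Corollary (b). They proved the lower bound $\psi_\Gamma(u)/\max_iu_i$ for $k\le3$, and asked whether it holds for all $k$.

Corollary (a) is the higher rank form of the Patterson–Sullivan dimension formula. For projective Anosov groups, Pozzetti, Sambarino and Wienhard [PSW2] proved the upper bound. Equality under suitable hypotheses is recorded as a conjecture in [St]. It was known in the following cases:

* irreducible Anosov subgroups of $\mathrm{SL}_3(\mathbb R)$, by Li, Pan and Xu and their work with Jiao [LPX, JLPX];
* hyperconvex representations [PSW1], and certain groups with Lipschitz limit set [PSW2, St];
* other special classes [Du, KMO, Y].

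Formulas for non-Riemannian premetrics are given in [DKO]. Zariski density cannot simply be dropped: a cocompact Fuchsian group in a corner of $\mathrm{SL}_3(\mathbb R)$ has projective limit set of dimension $1$ and affinity exponent $3/2$.

The formula of Theorem B was known for $\mathrm{SL}_2(\mathbb R)$ (Hochman–Solomyak [HS]), $\mathrm{SL}_3(\mathbb R)$ [LPX], and $\mathrm{SL}_2(\mathbb C)$ (Rapaport–Ren [RR]). For $\mathrm{SL}_d(\mathbb R)$, exact dimensionality and the upper bound are due to Rapaport [Rap] and Ledrappier–Lessa [LL]. Li, Pan and Zhang [LPZ] recently solved the parallel problem for self-affine sets in $\mathbb R^d$ under the strong open set condition. With overlaps, their formula involves the Furstenberg entropy, which their method does not determine.

The new results are the lower bounds for arbitrary $G$ and $\Theta$. Root multiplicities and coinciding Lyapunov exponents are allowed.

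### 1.3. Method

Following Ledrappier–Young theory, as developed in [LL], we study entropies of quotients of the open Bruhat cell. The main step, Theorem 2.1, says that each quotient either captures all the entropy or is saturated. No inverse theorem for entropy is used.

For a quotient by a normal subgroup, failure of small-scale translation invariance produces a factor of the Bernoulli shift. This factor and the past determine a coordinate of the limit point, and a relative entropy computation shows that all the entropy is captured (§3). The construction is related to Schmidt's essential values [Sch].

For other quotients, we pass to a nilpotent tangent group and generate the missing directions by commutators (§5). This is in the spirit of Einsiedler and Katok [EK].

## 2. Preliminaries

In §§2–6, $\mu$ is as in Theorem B. The letter $C$ denotes constants that may change from line to line.

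### 2.1. Coordinates

Let $A=\exp\mathfrak a$, and let $M$ be its centralizer in $K$. Put $\mathfrak n_\alpha=\mathfrak g_{-\alpha}$ and $\mathfrak n_S=\bigoplus_{\alpha\in S}\mathfrak n_\alpha$. Write $N_S=\exp\mathfrak n_S$ when this is a group. Put $\mathfrak n=\mathfrak n_\Sigma$, $N=N_\Sigma$, $P^-=MAN$ and $P=P_\Pi$.

We identify $N$ with $\mathfrak n$, and fix an $M$-invariant Euclidean norm making the root spaces orthogonal. Conjugation by $e^a$ multiplies $\mathfrak n_\alpha$ by $e^{-\alpha(a)}$.

Recall that $M^\circ$ acts irreducibly on each root space. Also $[\mathfrak n_\alpha,\mathfrak n_\beta]=\mathfrak n_{\alpha+\beta}$ when $\alpha,\beta,\alpha+\beta\in\Sigma$: the bracket is $M$-invariant, and it is nonzero by $\mathfrak{sl}_2$-theory.

Let $(g_i)_{i\in\mathbb Z}$ be independent with law $\mu$, on the Bernoulli space $\Omega$ with shift $\sigma$. Write $\mathcal P_n$ for the σ-algebra generated by the $g_i$ with $i\le n$. Put $g_{(m,n]}=(g_{m+1},\dots,g_n)$ and $\gamma_n=g_1\cdots g_n$.

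The forward limit $\xi\in G/P$ depends on the $g_i$ with $i\ge1$. The backward limit $\eta\in G/P^-$ is $\mathcal P_0$-measurable. They are almost surely transverse, and their shifts are $\xi_n=\gamma_n^{-1}\xi$ and $\eta_n=\gamma_n^{-1}\eta$.

Choose a Borel section $k:G/P^-\to K$. Define $x\in N$ by $\xi=k(\eta)xP$, and put $x_n=x\circ\sigma^n$. For $m\le n$, define
$$q_{m,n}=k(\eta_m)^{-1}g_{m+1}\cdots g_n\,k(\eta_n)=y_{m,n}c_{m,n}\in P^-,\qquad c_{m,n}=\mathsf m_{m,n}e^{a_{m,n}},$$
where $y_{m,n}\in N$, $\mathsf m_{m,n}\in M$ and $a_{m,n}\in\mathfrak a$. These variables are $\mathcal P_n$-measurable, $q_{0,1}$ is bounded, and
$$q_{m,n}x_n=x_mc_{m,n}.\tag{2}$$

We use three known facts about Zariski dense walks.

**(F1)** Almost surely $a_{0,n}/n\to\lambda\in\operatorname{int}\mathfrak a^+$. The law of $(a_{0,n}-n\lambda)/\sqrt n$ tends to a nondegenerate Gaussian. For some $c>0$, $d(\gamma_nP,\xi)\le e^{-cn}$ with probability tending to one. See [BQ1] and [BQ2, Theorem 4.16]; here $-a_{0,n}$ is the Iwasawa cocycle of $\gamma_n^{-1}$ at $\eta$.

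**(F2)** Let $v$ span a $P$-invariant line in a finite-dimensional representation of $G$. There are $C,c>0$ such that, writing $\xi=k'P$ with $k'\in K$, every linear form $l$ satisfies
$$\mathbb P\big(|l(k'v)|<\varepsilon\max_{k\in K}|l(kv)|\big)\le C\varepsilon^c.$$
The same holds for $P^-$ and $\eta$. This is Guivarc'h's theorem [BQ1, Theorem 14.1], applied to the irreducible proximal representation generated by $v$. In particular, $\mathbb E\log(2+|x|)<\infty$.

**(F3)** The inverse walk has finitely many ergodic stationary measures on $G/AN$ [GR]. The right action of $M$ permutes them, so each is $M^\circ$-invariant.

### 2.2. The entropy theorem

Call $T\subset\Sigma$ *admissible* if $\mathfrak n_{T^c}$ is a subalgebra. The map $(v,w)\mapsto vw$ from $\mathfrak n_T\times\mathfrak n_{T^c}$ to $N$ is then a triangular polynomial bijection of Jacobian one. It identifies
$$Q_T=N/N_{T^c}=P^-/MAN_{T^c}$$
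with $\mathfrak n_T$. An element of $NMe^a$ acts on $Q_T$ by a polynomial map of bounded degree, with constant Jacobian $\exp(-\sum_{\alpha\in T}d_\alpha\alpha(a))$.

Let $Y^T$ be the image of $x$ in $Q_T$, and put
$$h_T=I(g_1;Y^T\mid\mathcal P_0),\qquad\chi_T=\sum_{\alpha\in T}d_\alpha\alpha(\lambda),$$
where $I$ is mutual information. Since $Y^T=q_{0,n}\cdot(Y^T\circ\sigma^n)$, the chain rule gives
$$I(g_{(0,n]};Y^T\mid\mathcal P_0)=nh_T.\tag{3}$$

**Theorem 2.1.** *For every admissible $T$, we have $h_T\ge\min(h,\chi_T)$.*

This is proved in §§3–5. We first need three lemmas.

**Lemma 2.2.** *Let $W(\omega)\subset\mathfrak n$ be a measurable family of linear subspaces with $\operatorname{Ad}(c_{0,1})W(\sigma\omega)\subset W(\omega)$. Then almost surely $W=\mathfrak n_S$, for a fixed set $S$.*

*Proof.* By stationarity of the dimension, the inclusion is an equality. By (F1), there is a subsequence along which $|(\alpha-\beta)(a_{0,n})|\to\infty$ almost surely, for all distinct roots $\alpha,\beta$. Along it, $W\circ\sigma^n=\operatorname{Ad}(c_{0,n})^{-1}W$ approaches the compact set of subspaces that are sums of their intersections with the root spaces. By stationarity, $W$ lies in that set. Hence $W=\mathsf m_{0,1}(W\circ\sigma)$.

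Consider the measure-preserving skew product
$$(\omega,\mathsf m)\mapsto(\sigma\omega,\mathsf m_{0,1}^{-1}\mathsf m)\quad\text{on }\Omega\times M.\tag{4}$$
It is the path space of the stationary Markov chain $(g_n,z_n)$, where $z_0=k(\eta)\mathsf mAN$ and $z_n=g_n^{-1}z_{n-1}$. The function $\mathsf m^{-1}W(\omega)$ is invariant. It is therefore measurable with respect to both the past and the future of the chain, so it is a function of $z_0$. This function is almost surely constant for each ergodic stationary measure.

By (F3), $W$ is $M^\circ$-invariant. So it is a sum of root spaces, and it is constant by ergodicity. ∎

**Lemma 2.3.** *Let $X$ be a manifold. Let $G_n:\Omega\times X\to[-1,1]$ be measurable and locally Lipschitz on $X$, uniformly in $n$ and $\omega$. Along a subsequence, there is $\Phi$ with the same bounds such that*
$$\mathbb E[\phi\,G_n(\omega,W_n)]\to\mathbb E[\phi\,\Phi(\omega,W)]$$
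*whenever $\phi$ is bounded and $W_n\to W$ almost surely. The variables $\phi,W_n,W$ may be defined on any extension of $\Omega$.*

*Proof.* Take weak-* limits in $L^\infty(\Omega)$ at a countable dense set of points of $X$, and extend by continuity. For constant $W_n=W$, the claim follows by conditioning $\phi$ on $\omega$. The general case follows by approximating $W$ by simple functions. ∎

For $\beta\in\Pi$, let $\pi_\beta:N\to\mathfrak n_\beta$ be the coordinate homomorphism. Exponential separation is used only in the next lemma.

**Lemma 2.4.** *For each $\beta\in\Pi$ there is an integer $C_0\ge2$ such that*
$$H(\gamma_n\mid\eta,\ \pi_\beta(x),\ g_{(n,C_0n]})=o(n).$$

*Proof.* Take an irreducible proximal representation $V$ whose highest weight line has stabilizer $P_{\{\beta\}}$. Give it a $K$-invariant inner product with orthogonal weight spaces. Let $v_0$ be a unit highest weight vector, and let $\operatorname{pr}$ be the projection onto the weight space $\mathfrak n_\beta v_0$. For $z\in N$, we have $\langle zv_0,v_0\rangle=1$ and $\operatorname{pr}(zv_0)=\pi_\beta(z)v_0$. Define
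$$\mathsf B(w,w')=\langle w,v_0\rangle\operatorname{pr}w'-\langle w',v_0\rangle\operatorname{pr}w,$$
$$\Delta_{\gamma,\gamma'}(k,k')=\|\mathsf B(k^{-1}\gamma k'v_0,\ k^{-1}\gamma'k'v_0)\|^2\qquad(k,k'\in K).$$
The vector $\mathsf B(w,w')$ is the top weight component of $w\wedge w'$. So the quadratic form $\|\mathsf B\|^2$ on $\wedge^2V$ is a $P^-$-eigenvector.

Declare two lines $\mathbb Rv,\mathbb Rv'\in G/P_{\{\beta\}}$ equivalent if $\mathsf B(gv,gv')=0$ for all $g\in G$. This says that the rational functions $g\mapsto\operatorname{pr}(gv)/\langle gv,v_0\rangle$ for $v$ and $v'$ coincide. It is a $G$-invariant equivalence relation, with more than one class since $\pi_\beta$ is nonconstant. As $P_{\{\beta\}}$ is a maximal subgroup, the relation is equality.

Since $G=P^-K$, it follows that $\Delta_{\gamma,\gamma'}\equiv0$ only if $\gamma,\gamma'$ agree in the simple factor containing $\beta$. Now $\max\Delta_{\gamma,\gamma'}$ is a continuous semialgebraic function of $(\gamma,\gamma')$. If $\delta$ is the distance between the two matrices in that factor, the global Łojasiewicz inequality [BCR, §2.6] gives, for suitable constants,
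$$\delta^{C'}\le C(\|\gamma\|+\|\gamma'\|)^{C}\max\Delta_{\gamma,\gamma'}.$$
Thus $\max\Delta_{\gamma,\gamma'}\ge e^{-Cn}$ for distinct $\gamma,\gamma'\in\operatorname{supp}\mu^{*n}$.

The function $\Delta_{\gamma,\gamma'}$ is linear in $k\cdot\|\mathsf B\|^2$ and in $(k'v_0)^{\otimes4}$. Take $k=k(\eta)$ and $k'P=\xi_n$, which are independent. Apply (F2) in each variable and take a union bound. With probability tending to one, $\Delta_{\gamma,\gamma'}(k,k')\ge e^{-Cn}$ for all distinct pairs.

Put $w=v_0+\pi_\beta(x)v_0$. The vector $k^{-1}\gamma_nk'v_0$ is a multiple of $xv_0$ by a scalar of size at most $e^{Cn}$. On the event above, $\|\mathsf B(w,k^{-1}\gamma k'v_0)\|$ therefore vanishes for $\gamma=\gamma_n$, and is at least $e^{-Cn}$ for every other $\gamma\in\operatorname{supp}\mu^{*n}$.

Also $\|w\|\le e^n$ with probability tending to one. So $\eta$, $w$ and an $e^{-Cn}$-approximation of $\xi_n$, with a larger $C$, determine $\gamma_n$. By (F1), $g_{(n,C_0n]}$ provides this approximation with probability tending to one if $C_0$ is large. Fano's inequality finishes the proof. ∎

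## 3. Normal quotients: asymptotic invariance

In §§3–4, assume that $T\neq\emptyset$, that $\mathfrak n_{T^c}$ is an **ideal**, and that $h_T<h$. Then $Q=Q_T$ is a nilpotent group. The group $R=Q\rtimes MA$ is a quotient of $P^-$, and it acts on $Q$ by $(uc)\cdot z=uczc^{-1}$. In these two sections, $x_n$ and $q_{m,n}$ denote their images in $R$.

Give $R$ a left-invariant Riemannian distance, truncated at $1$. Let $\mathcal X$ be the compact metrizable space of $1$-Lipschitz functions $R\to[-1,1]$, with the continuous action $(rF)(w)=F(r^{-1}w)$.

**Proposition 3.1.** *If $F_n:\Omega\to\mathcal X$ are $\mathcal P_0$-measurable and $u\in Q$, then*
$$\mathbb EF_n(xc_{0,n}u)-\mathbb EF_n(xc_{0,n})\to0.$$

*Proof.* **Step 1: passing to a limit.** Call $\Phi:\Omega\to\mathcal X$ *coherent* if $q_{-j,0}\Phi$ is $\mathcal P_{-j}$-measurable for all $j\ge0$.

Apply Lemma 2.3 to any subsequence of
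$$G_n(\omega,w)=F_n(\sigma^{-n}\omega)(q_{-n,0}w).$$
The limit $\Phi$ is coherent, because $G_n(\omega,q_{-j,0}^{-1}w)$ is $\mathcal P_{-j}$-measurable for $n\ge j$. By (2), the difference in the proposition converges along the resulting subsequence to $\mathbb E[\Phi(xu)-\Phi(x)]$. It suffices to prove that every coherent map is almost surely fixed by $Q$.

**Step 2: the common stabilizer.** Choose a sequence $\boldsymbol\Phi=(\Phi^i)$ that is dense among coherent maps for convergence in probability. Its stabilizer almost surely fixes any given coherent map.

If $\Phi$ is coherent, so are $q_{0,1}(\Phi\circ\sigma)$ and $q_{-1,0}^{-1}(\Phi\circ\sigma^{-1})$. Hence $\operatorname{Stab}\boldsymbol\Phi=q_{0,1}\operatorname{Stab}(\boldsymbol\Phi\circ\sigma)q_{0,1}^{-1}$. Put $\Psi=x^{-1}\boldsymbol\Phi$ and $\mathcal H=\operatorname{Stab}\Psi$. By (2),
$$\mathcal H\circ\sigma^{-n}=c_{-n,0}\,\mathcal H\,c_{-n,0}^{-1}.$$
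Poincaré recurrence for (4) gives, almost surely, a sequence $n_i\to\infty$ with $\Psi\circ\sigma^{-n_i}\to\Psi$ and $\mathsf m_{-n_i,0}\to1$. Writing $c_i=c_{-n_i,0}$, we obtain
$$r_i\in\mathcal H,\quad c_ir_ic_i^{-1}\to r\quad\Longrightarrow\quad r\in\mathcal H.\tag{5}$$
Conjugation by $c_i$ contracts $Q$ to the identity. So if $vl\in\mathcal H$, with $v\in Q$ and $l\in MA$, then (5) gives $l\in\mathcal H$. Thus
$$\mathcal H=(\mathcal H\cap Q)(\mathcal H\cap MA).\tag{6}$$

By Lemma 2.2, the Lie algebra generated by $\log(\mathcal H\cap Q)$ is a fixed sum of root spaces. Suppose that it is all of $\operatorname{Lie}Q$. A closed subgroup of $Q$ contained in no proper connected subgroup is cocompact [Rag, Theorem 2.1]. Given $v\in Q$, we may therefore write $c_i^{-1}vc_i=r_iw_i$, with $r_i\in\mathcal H\cap Q$ and $w_i$ bounded. Then (5) gives $v\in\mathcal H$. So $Q\subset\mathcal H$, as required.

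Otherwise the algebra omits a simple root $\beta\in T$, and $\pi_\beta$ vanishes on $\mathcal H\cap Q$. We show that this contradicts $h_T<h$.

**Step 3: a factor which, with the past, determines $\pi_\beta(x)$.** We record the $\mathfrak a$-cocycle at small entropy cost. Fix a lattice in $\mathfrak a$ and a fundamental cube. Let $\theta_0$ be uniform in the cube and independent of $\omega$. Define $\theta_n$ in the cube, for $n\in\mathbb Z$, by $\theta_{n+1}\equiv\theta_n+a_{n,n+1}$ modulo the lattice. The extended process is stationary.

Fix a large integer $\ell$. The lattice-valued variables
$$b_j=\theta_{j\ell}+a_{j\ell,(j+1)\ell}-\theta_{(j+1)\ell}$$
have size $O(\ell)$, so $H(b_0)\le C\log\ell$. Let $\mathcal B$ be the σ-algebra generated by all the $b_j$. Put
$$\mathcal C_n=\mathcal P_n\vee\theta_n\vee x_n,\qquad\mathcal E=\bigcap_{j\in\mathbb Z}(\mathcal C_{j\ell}\vee\mathcal B).$$
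For $m<n$ we have $\mathcal C_n=\mathcal C_m\vee g_{(m,n]}$. The σ-algebra $\mathcal E$ is invariant under the $\ell$-th power of the shift.

For $n=j\ell>0$, identity (2) gives
$$e^{\theta_0}\Psi=\mathsf m_{-n,0}^{-1}\,\exp(\theta_{-n}-b_{-j}-\dots-b_{-1})\,x_{-n}^{-1}\,(q_{-n,0}\boldsymbol\Phi).$$
By coherence, the $M$-orbit of $e^{\theta_0}\Psi$ is measurable for every $\mathcal C_{-n}\vee\mathcal B$. Hence it is $\mathcal E$-measurable.

Take two samples that are conditionally independent over $\mathcal E\vee\mathcal P_0$, with coordinates $x,x'$. They have the same $\boldsymbol\Phi$, and $x'^{-1}\boldsymbol\Phi=lx^{-1}\boldsymbol\Phi$ for some $l\in MA$. So $x^{-1}x'l\in\mathcal H$. By (6), $\pi_\beta(x)=\pi_\beta(x')$. Therefore $\pi_\beta(x)$ is $\mathcal E\vee\mathcal P_0$-measurable.

**Step 4: relative entropy.** Put $h_*=\ell^{-1}H(g_{(0,\ell]}\mid\mathcal E\vee\mathcal P_0)$. The chain rule and stationarity give
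$$jH(b_0)\ge I(g_{(0,j\ell]};b_0,\dots,b_{j-1}\mid\mathcal C_0)=\sum_{i=1}^jI(g_{(0,\ell]};b_0,\dots,b_{i-1}\mid\mathcal C_0).$$
The $b_i$ with $i<0$ are $\mathcal C_0$-measurable. Letting $j\to\infty$, we get $I(g_{(0,\ell]};\mathcal B\mid\mathcal C_0)\le H(b_0)$. Since $\mathcal E\vee\mathcal P_0\subset\mathcal C_0\vee\mathcal B$, equation (3) yields
$$h_*\ge H(\mu)-h_T-C\ell^{-1}\log\ell.\tag{7}$$

For multiples $n$ of $\ell$, invariance of $\mathcal E$ gives
$$H(g_{(0,n]}\mid\mathcal E\vee\mathcal P_0)=nh_*,\qquad H(g_{(0,n]}\mid\mathcal E)=nh_*+o(n).$$
Consequently
$$H(g_{(0,n]}\mid\mathcal E\vee\mathcal P_0\vee g_{(n,C_0n]})\ge C_0nh_*-H(g_{(n,C_0n]}\mid\mathcal E)=nh_*-o(n).$$
By Step 3 and Lemma 2.4, the left side is at most
$$H(g_{(0,n]}\mid\gamma_n)+o(n)=n(H(\mu)-h)+o(n).$$
With (7), this gives $h\le h_T+C\ell^{-1}\log\ell$. Letting $\ell\to\infty$ gives the contradiction. ∎

## 4. Normal quotients: deterministic scales

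Proposition 3.1 concerns the random scale $a_{0,n}$. We now pass to the scale $n\lambda$.

Let $d$ be the left-invariant Riemannian metric on $Q$ defined by our norm, and let $B$ be its unit ball. Let $u_0,u_1,\dots$ be uniform in $B$, independent of each other and of $\omega$. Put $\hat u_n=e^{n\lambda}u_ne^{-n\lambda}$, and define
$$U_n=\cdots\hat u_{n+2}\,\hat u_{n+1}\,\hat u_n,\qquad J_{m,n}=I(u_n;xU_n\mid\mathcal P_m).$$
The product converges. The variable $e^{-n\lambda}U_ne^{n\lambda}$ has a fixed bounded density with compact support.

**Lemma 4.1.** $\sum_{n=m}^{2m-1}J_{m,n}=o(m)$.

*Proof.* Let $\rho$ be the conditional law of $x$ given $\mathcal P_0$. For a large fixed $p$, define a $\mathcal P_0$-measurable function on $R$ by
$$f(r)=\log\int(1+d(e,r^{-1}\cdot z))^{-p}\,d\rho(z).$$
The variable $f(x)$ is integrable. For $u\in Q$, $\mathsf m\in M$ and $a\in\mathfrak a$,
$$|f(ru)-f(r)|\le p\,d(e,u),\qquad|f(r\mathsf me^a)-f(r)|\le C|a|.\tag{8}$$
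For all $L\ge1$ and $z\in Q$,
$$\int_B\big(1+d(e,e^{-L\lambda}u^{-1}ze^{L\lambda})\big)^{-p}du\le Ce^{-L\chi_T}(1+d(e,z))^{-p}.$$
For $d(e,z)\le2$, this follows by changing variables and integrating over all of $Q$. For $d(e,z)>2$, it follows for large $p$ because the conjugation expands distances by at least $e^{L\min_\alpha\alpha(\lambda)}$.

Put $F(r)=f(re^{L\lambda})-f(r)$. By Jensen's inequality and (8), the average of $F(ru)$ over $u\in B$ is at most $-L\chi_T+C$. For fixed $L$, the function $F$ is bounded and Lipschitz. Proposition 3.1 and (8) therefore give
$$\limsup_n\mathbb E\big[f(xc_{0,n+L})-f(xc_{0,n})\big]\le-L\chi_T+C+C\,\mathbb E|a_{0,L}-L\lambda|.$$
Sum over $n$, let $L\to\infty$, and use (8) again. We obtain
$$\mathbb Ef(xe^{m\lambda})\le-m\chi_T+o(m).\tag{9}$$

Write $\mathfrak h$ for differential entropy conditional on $\mathcal P_m$. Right invariance of Haar measure gives $J_{m,n}=\mathfrak h(xU_n)-\mathfrak h(xU_{n+1})$. Telescope, and apply $q_{0,m}^{-1}$ to both remaining variables. With $U'_n=c_{0,m}^{-1}U_nc_{0,m}$, this gives
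$$\sum_{n=m}^{2m-1}J_{m,n}=\mathfrak h(x_mU'_m)-\mathfrak h(x_mU'_{2m}).$$
The first term is at most
$$C\,\mathbb E\log(2+|x_mU'_m|)\le C+C\,\mathbb E|a_{0,m}-m\lambda|=o(m).$$
For the second, put $a=2m\lambda-a_{0,m}$. The conditional density of $x_mU'_{2m}$, evaluated at $x_mU'_{2m}$, is at most
$$C\exp\Big((f\circ\sigma^m)(x_me^a)+\sum_{\alpha\in T}d_\alpha\alpha(a)\Big).$$
By (8) and (9), the expected logarithm of this bound is at most $o(m)$. ∎

## 5. Proof of Theorem 2.1

Let $T\neq\emptyset$ be admissible with $h_T<h$, and write $Y=Y^T$. We must show that $h_T\ge\chi_T$. Here $x$ again lies in $N$.

### 5.1. A geometry adapted to the fibres

Let $Z(\omega)$ be the support of the conditional law of $x$ given $\mathcal P_0\vee Y$, translated on the left by $x^{-1}$. Then $e\in Z\subset N_{T^c}$. Conditioning also on $g_1$ shrinks the support, and $\mathcal P_0\vee Y\vee g_1=\mathcal P_1\vee(Y\circ\sigma)$. So (2) gives
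$$c_{0,1}(Z\circ\sigma)c_{0,1}^{-1}\subset Z.\tag{10}$$
By Lemma 2.2, the Lie algebra generated by $\log Z$ is $\mathfrak n_S$, for a fixed $S\subset T^c$.

Define weights by induction on height:
$$\tau_\alpha=0\quad(\alpha\in S),\qquad\tau_\alpha=\min\big(\{\alpha(\lambda)\}\cup\{\tau_\beta+\tau_{\beta'}:\beta,\beta'\in\Sigma,\ \beta+\beta'=\alpha\}\big)\quad(\alpha\notin S).$$
They are subadditive. They are positive off $S$, because $S$ is closed under addition of roots.

Let $T_0=\{\alpha:\tau_\alpha=\alpha(\lambda)\}$. This set contains the simple roots outside $S$, so it is nonempty. By subadditivity, $\mathfrak n_{T_0^c}$ is an ideal containing $\mathfrak n_S$. Hence $\mathcal P_0\vee Y$ determines $Y^{T_0}$, and
$$h_{T_0}\le h_T<h.$$
Thus Lemma 4.1 applies to $T_0$.

Let $\delta_n$ multiply $\mathfrak n_\alpha$ by $e^{-n\tau_\alpha}$. The group laws $v*_nw=\delta_n^{-1}(\delta_nv\cdot\delta_nw)$ on $\mathfrak n$ converge to a nilpotent group law $*$. Its bracket on $\mathfrak n_\alpha\times\mathfrak n_\beta$ is the original one when $\tau_{\alpha+\beta}=\tau_\alpha+\tau_\beta$, and zero otherwise. The limit algebra has these properties:

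* $MA$ acts by automorphisms, and $\mathfrak q=\mathfrak n_{\Sigma\setminus S}$ is an ideal.
* $\mathfrak n_S$ is a subalgebra with its original bracket.
* $\mathfrak n_{T_0}$ is a subalgebra, and $(\mathfrak n_{T_0},*)$ is the group $Q_{T_0}$.
* $\mathfrak n_S$ and $\mathfrak n_{T_0}$ generate the whole algebra. Indeed, every other root is a sum $\beta+\beta'$ on which $\tau$ is additive.

Let $d_n$ be the left-invariant Riemannian metric on $N$ with norm $|\delta_n^{-1}(\cdot)|$ at the identity. Since the laws $*_n$ have bounded coefficients,
$$d_n(e,\delta_nv)\le|v|\le C(1+d_n(e,\delta_nv))^C.$$
The Riemannian volume is $\operatorname{vol}_n=e^{n|\tau|}\operatorname{Leb}$, where $|\tau|=\sum d_\alpha\tau_\alpha$.

### 5.2. Invariance in all directions of $\mathfrak q$

**Lemma 5.1.** *There is a set $\mathcal D\subset\mathbb N$ of density one with the following property. Let $F_n:N\to[-1,1]$ be $\mathcal P_0$-measurable random functions that are $1$-Lipschitz for $d_n$. Then for every $v\in\mathfrak q$,*
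$$\mathbb EF_n(x\,\delta_nv)-\mathbb EF_n(x)\to0\qquad(n\to\infty,\ n\in\mathcal D).$$

*Proof.* Choose $0<\varepsilon<1/2$ with $\tau_\alpha<(1-2\varepsilon)\alpha(\lambda)$ for all $\alpha\notin T_0$. Let $m=m(n)$ be the largest integer of the form $\lceil(1+\varepsilon)^j\rceil$ not exceeding $n$. Then $m\ge(1-\varepsilon)n$.

By Lemma 4.1 for $T_0$, the sequence $J_{m(n),n+L}$ tends to zero in Cesàro mean for each fixed $L\ge0$. Choose $\mathcal D$ of density one along which all these sequences tend to zero.

Apply Lemma 2.3 to $G_n(\omega,w)=F_n(x\,\delta_nw)$ along any subsequence of $\mathcal D$. It suffices to show that the limit $\Phi(\omega,\cdot)$ is left invariant under $(\mathfrak q,*)$.

**Invariance under $\mathfrak n_{T_0}$.** Write $\bar z\in\mathfrak n_{T_0}$ for the linear projection of $z\in N$. Regard the variables $U_n$ of §4 as points of $\mathfrak n_{T_0}\subset N$. Fix $L$, and put
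$$y=y_{0,m},\qquad z=y^{-1}xU_{n+L}.$$
We claim that $d_n(z,\bar z)\to0$ in probability.

Put $b=(1-\varepsilon)m\lambda$. Since $y^{-1}x=c_{0,m}x_mc_{0,m}^{-1}$, we have $e^{-b}ze^b\to e$ in probability. The same then holds for $\bar z$ and for $z^{-1}\bar z$. But $z^{-1}\bar z\in N_{T_0^c}$. With probability tending to one, its $\alpha$-coordinate is at most
$$e^{-\alpha(b)}\le e^{-(1-2\varepsilon)n\alpha(\lambda)}=o(e^{-n\tau_\alpha}).$$
This proves the claim.

The point $y\bar z$ is a function of $\mathcal P_m$ and $\bar x*U_{n+L}$. For fixed $w$, the variable $F_n(xU_{n+L}\,\delta_nw)$ is therefore a bounded function of these data, up to an error tending to zero in $L^1$.

Let $\phi$ be bounded and $\mathcal P_j$-measurable for some $j$. Let $\phi'$ be bounded with mean zero on $B$. Since $J_{m,n+L}\to0$, Pinsker's inequality gives
$$\mathbb E\big[\phi\,\phi'(u_{n+L})\,F_n(xU_{n+L}\,\delta_nw)\big]\to0.$$
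The pair $(\delta_n^{-1}U_{n+L},u_{n+L})$ has the law of $(U_L,u_L)$ and is independent of $\omega$. Passing to the limit,
$$\mathbb E\big[\phi\,\phi'(u_L)\,\Phi(\omega,U_{L+1}*\delta_Lu_L*w)\big]=0.$$

Let $\Phi_L(\omega,w)$ be the average of $\Phi(\omega,U_{L+1}*w)$ over $U_{L+1}$. By the last identity and continuity, almost surely $\Phi_L(\omega,\delta_Lu*w)$ is independent of $u\in B$, for every $w$. The set $\delta_LB$ generates $(\mathfrak n_{T_0},*)$, so $\Phi_L$ is left invariant under this group. Letting $L\to\infty$ gives the same for $\Phi$.

**Invariance under conjugates.** Let $\omega,\omega'$ be conditionally independent over $\mathcal P_0\vee Y$, and put $s=x^{-1}x'\in N_S$. Given $\omega$, the law of $s$ has support $Z(\omega)$.

Since $\delta_ns=s$, we have $G_n(\omega',w)=G_n(\omega,s*_nw)$. Lemma 2.3 gives
$$\Phi(\omega',w)=\Phi(\omega,s*w)\quad\text{almost surely}.$$
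Hence the closed left stabilizer of $\Phi(\omega,\cdot)$ contains $s*\mathfrak n_{T_0}*s^{-1}$ for every $s\in Z(\omega)$. Let $\mathfrak w(\omega)\subset\mathfrak q$ be the subalgebra of the limit algebra generated by these conjugates. It contains $\mathfrak n_{T_0}$.

By (10) and Lemma 2.2, $\mathfrak w$ is constant. On the other hand, $Z(\omega')=s^{-1}Z(\omega)$, so $\mathfrak w(\omega')=s^{-1}*\mathfrak w(\omega)*s$. Thus $Z(\omega)$ normalizes $\mathfrak w$. Its adjoint action is unipotent, so $\mathfrak n_S$ normalizes $\mathfrak w$ as well.

Now $\mathfrak n_S+\mathfrak w$ is a subalgebra containing $\mathfrak n_S$ and $\mathfrak n_{T_0}$. It is therefore the whole algebra, and $\mathfrak w=\mathfrak q$. ∎

### 5.3. From invariance to entropy

Let $\rho$ be the law of $x\in N$ given $\mathcal P_0$. For a large fixed $p$, put
$$f_n(z)=\log\int(1+d_n(z,z'))^{-p}\,d\rho(z').$$
Then $\int e^{f_n}\,d\operatorname{vol}_n\le C$. For fixed $L$, the functions $F_n=f_{n+L}-f_n$ are bounded and $d_n$-Lipschitz, uniformly in $n$.

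Let $v$ and $s$ be independent and uniform in the unit balls of $\mathfrak q$ and $\mathfrak n_S$, and put $z=x\,(\delta_nv)\,s$. Given $\mathcal P_0$, the density of $z$ with respect to $\operatorname{vol}_n$ is at most $Ce^{f_n}$. Jensen's inequality gives
$$\mathbb EF_n(z)\le\log\mathbb Ee^{f_{n+L}(z)-f_n(z)}\le-L|\tau|+C.$$
Since $\tau$ vanishes on $S$, we have $|F_n(z)-F_n(x\,\delta_nv)|\le2p$. By Lemma 5.1, $\mathbb EF_n(x)\le-L|\tau|+C+o(1)$ along $\mathcal D$. Summing over $n$ and then letting $L\to\infty$, we obtain
$$\mathbb Ef_n(x)\le-n|\tau|+o(n).$$
Let $\mathcal Q_n$ be a partition of $N$ into sets of $d_n$-diameter at most $2$, each containing an open ball of radius $1/2$. It follows that
$$H(\mathcal Q_n(x)\mid\mathcal P_0)\ge n|\tau|-o(n).\tag{11}$$

Put $D=\dim Q_T$ and $r=e^{-C_1m}$, with $C_1$ large. Let $[Y]_r$ be the cube of the $r$-grid containing $Y$. Take $n=C_2m$, with $C_2$ an integer so large that $e^{-n\tau_\alpha}\le r$ for all $\alpha\notin S$.

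The variable $j=\lceil\log(2+|x|)\rceil$ has finite mean, hence finite entropy. Every point of $\mathcal Q_n(x)$ has norm at most $e^{Cj}$. Because $S\subset T^c$, its image in $Q_T$ is within $e^{Cj}r$ of $Y$. Given $j$ and $[Y]_r$, the atom $\mathcal Q_n(x)$ thus lies in a known set of Lebesgue measure at most $e^{Cj}r^D$. There are at most $e^{Cj}r^De^{n|\tau|}$ such atoms. By (11),
$$H([Y]_r\mid\mathcal P_0)\ge D\log(1/r)-o(m).$$

Next put $j'=j\circ\sigma^m$. The polynomial maps $q_{0,m}^{\pm1}$ have coefficients at most $e^{Cm}$. If $C_1$ is large, the cube $[Y]_r$ therefore lies in the image under $q_{0,m}$ of the ball of radius $e^{Cj'}$ about $0$. Counting cubes with the Jacobian formula gives
$$H([Y]_r\mid\mathcal P_m)\le D\log(1/r)-m\chi_T+C.$$
Subtracting and using (3), we get $mh_T\ge m\chi_T-o(m)$. This proves Theorem 2.1. ∎

## 6. Proof of Theorem B

Order $\Sigma_\Theta$ as in (1), with $u=\lambda$. Each $T_j=\{\alpha_1,\dots,\alpha_j\}$ is admissible. Indeed, if a root of $T_j$ is a sum of two positive roots, then one summand lies in $\Sigma_\Theta$ and has a smaller value at $\lambda$.

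Write $h_j=h_{T_j}$ and $Q_j=Q_{T_j}$. The open cell of $\mathcal F_\Theta$ opposite to $\eta$ is $k(\eta)Q_r$, and $h_r$ is the Furstenberg entropy of $\nu_\Theta$. By Theorem 2.1 and (1),
$$s_*:=\sum_jh_j\Big(\frac1{t_j}-\frac1{t_{j+1}}\Big)\ge D_\Theta(h,\lambda).\tag{12}$$

We prove the lower bound in a form that tolerates sparse changes of the letters. This will be needed in §7.

Fix $\eta\in G/P^-$. A sequence $g=(g_1,g_2,\dots)$ in $\operatorname{supp}\mu$ and a flag $\xi$ transverse to $\eta$ define $\eta_n,\xi_n,x_n,q_{0,n}$ as before. Call $(g,\xi)$ *generic* if

* $a_{0,n}/n\to\lambda$ and $\log(2+|x_n|)=o(n)$;
* the triples $(g_{n+1},\eta_n,\xi_n)$ equidistribute to their stationary law.

**Proposition 6.1.** *Let $\mathbb P'$ be a probability measure on generic pairs. Suppose that the cylinders satisfy $\mathbb P'[g_1,\dots,g_n]\le e^{-nH(\mu)+o(n)}$ almost surely. Then every Borel set $E\subset\mathcal F_\Theta$ that contains the image of $\xi$ with positive probability has $\dim_HE\ge s_*$.*

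*Proof.* Put $X_j=G/MAN_{T_j^c}$, a bundle over $G/P^-$ with fibre $Q_j$. The point $z^j=k(\eta)Y^{T_j}\in X_j$ is a continuous equivariant function of the transverse pair $(\eta,\xi)$. For the stationary process, $H(g_1\mid z^j)=H(\mu)-h_j$.

Fix $\varepsilon>0$. Approximate the conditional law of $g_1$ given $z^j$ by positive probability vectors $p_j(\cdot\mid z)$, continuous in $z$ and constant outside a compact set, so that
$$\mathbb E\log p_j(g_1\mid z^j)\ge h_j-H(\mu)-\varepsilon.$$
By Egorov's theorem, choose a set $\mathcal G$ of positive $\mathbb P'$-measure on which $\xi$ projects into $E$ and $x$ is bounded. We also require uniform convergence on $\mathcal G$ in the assumed asymptotics and in the averages of the $\log p_j$.

Consider a ball of radius $e^{-L}$ in $Q_r$. Let $Y_*^j$ be the image of its centre in $Q_j$. Put $n_j=\lfloor(1-\varepsilon)L/t_j\rfloor$, so that $n_{r+1}=0$. Give each word of length $n_1$ the weight
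$$W(g)=\prod_{j=1}^r\ \prod_{n=n_{j+1}}^{n_j-1}p_j\big(g_{n+1}\mid\gamma_n^{-1}k(\eta)Y_*^j\big).$$
Each factor is a probability for the next letter that depends only on earlier letters. So these weights sum to one.

Suppose that $(g,\xi)\in\mathcal G$ projects into the ball. Then $x^{-1}Y_*^j=O(e^{-L})$. For $n\le n_j$, the map $c_{0,n}^{-1}$ expands $Q_j$ by at most $e^{(1-\varepsilon)L+o(L)}$. Hence
$$q_{0,n}^{-1}Y_*^j=x_nc_{0,n}^{-1}x^{-1}Y_*^j$$
is within $e^{-\varepsilon L+o(L)}$ of the image of $x_n$ in $Q_j$. Uniform continuity and genericity give, for large $L$,
$$\log W(g)\ge\sum_j(n_j-n_{j+1})(h_j-H(\mu))-C\varepsilon L.$$
Thus $\mathbb P'[g_1,\dots,g_{n_1}]\le W(g)\,e^{-(s_*-C\varepsilon)L}$. Summing over words, the part of $\mathcal G$ that projects into the ball has measure at most $e^{-(s_*-C\varepsilon)L}$. Apply the mass distribution principle and let $\varepsilon\to0$. ∎

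By the ergodic theorem, the proposition applies to the original walk for almost every $\eta$. So the lower local dimension of $\nu_\Theta$ is at least $s_*$ almost everywhere.

For the upper bound, fix a typical $\eta$ and $\varepsilon>0$. By the Shannon theorem for random walks [KV], almost surely $\gamma_n$ eventually lies in a deterministic set of at most $e^{n(h+\varepsilon)}$ elements. Moreover
$$x=y_{0,n}\,(c_{0,n}x_nc_{0,n}^{-1}),$$
where $y_{0,n}$ is determined by $\eta$ and $\gamma_n$, and converges to $x$.

A full measure subset of $\mathcal F_\Theta$ is therefore a countable union of sets with the following property. For all large $n$, each is covered by $e^{n(h+\varepsilon)}$ uniformly Lipschitz images of a box with $d_{\alpha_j}$ sides of length $e^{-nt_j+C\varepsilon n}$, $1\le j\le r$. Cover these boxes by balls of radius $e^{-nt}$. This bounds the packing dimension by
$$\frac{h+\sum_jd_{\alpha_j}(t-t_j)_++C\varepsilon}{t}.$$
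By (1), the upper local dimension is at most $D_\Theta(h,\lambda)$ almost everywhere.

This proves the dimension formula and forces equality in (12). The coefficient of $h_r$ there is positive, so $h_r=\min(h,\chi_r)$. ∎

## 7. Proof of Theorem A

### 7.1. Upper bounds

Write $\gamma=k_\gamma e^ak'_\gamma$ with $a=\kappa(\gamma)$. If $d(ke^{\mathfrak a^+}o,\gamma o)\le R$, then $d(ke^ao,\gamma o)\le2R$. So $b=e^{-a}k_\gamma^{-1}ke^a$ is bounded in terms of $R$.

Let $v_0$ be a unit highest weight vector whose line has stabilizer $P_\Theta$. Since $bv_0$ is bounded, the lower weight components of $k_\gamma^{-1}kv_0$ are $O(e^{-\min_{\alpha\in\Theta}\alpha(a)})$. When this minimum is large,
$$|\langle bv_0,v_0\rangle|=|\langle k_\gamma^{-1}kv_0,v_0\rangle|\ge\tfrac12.$$
Then $bP_\Theta$ lies in a fixed compact subset of the open cell. The shadow of $\gamma$ consequently lies in the $k_\gamma$-translate of a box with sides $O(e^{-\alpha(a)})$, $\alpha\in\Sigma_\Theta$. Its $s$-dimensional Hausdorff content is $O(e^{-\varphi_s(a)})$.

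Summing over $\gamma$ gives $\dim_H\Lambda_\Theta^{\rm con}\le s_\Theta(\Gamma)$ under the hypothesis of part 2.

For $\Lambda_\Theta(u)$ we need only the $\gamma$ with $\kappa(\gamma)=nu+O(1)$ for some $n\in\mathbb N$. For each $n$ there are at most $e^{n\psi_\Gamma(u)+o(n)}$ of these. The sum therefore converges when $\varphi_s(u)>\psi_\Gamma(u)$. This is the upper bound in part 1.

### 7.2. Random walks in a prescribed direction

Fix $u\in\operatorname{int}\mathcal L$. We use Schottky semigroups as in [AMS, B, Q]; compare the variational principle of [JLPX].

Choose a loxodromic $\gamma_*\in\Gamma$, with attracting and repelling flags $\xi_*$ and $\eta_*$. Choose small closed balls $O^+$ and $O^-$ about them, with all pairs transverse. Let $\Gamma^+$ be the semigroup of $\gamma\in\Gamma$ such that $\gamma$ maps $O^+$ into itself and $\gamma^{-1}$ maps $O^-$ into itself, both with Lipschitz constant at most $1/2$.

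For $\gamma\in\Gamma^+$ and $\eta\in O^-$, define $a(\gamma,\eta)$ by $k(\eta)^{-1}\gamma k(\gamma^{-1}\eta)\in NMe^{a(\gamma,\eta)}$. If $k(\eta)xP\in\gamma O^+$, then
$$\gamma\in k(\eta)\,x\,e^{a(\gamma,\eta)}\mathcal K,\qquad a(\gamma,\eta)=\kappa(\gamma)+O(1),\tag{13}$$
where $\mathcal K$ is a fixed compact set. The first statement is (2), since coordinates of pairs in $O^-\times O^+$ are bounded. The second follows from the first, since contraction on $O^+$ gives $\alpha(a(\gamma,\eta))\ge-C$ for all $\alpha\in\Sigma$.

There is a finite set $F\subset\Gamma$ such that $F\gamma F$ meets $\Gamma^+$ whenever $\gamma\in\Gamma$ and $\min_{\alpha\in\Pi}\alpha(\kappa(\gamma))$ is large. To see this, use Zariski density and compactness to choose $f_1,f_2$ from a fixed finite subset of $\Gamma$ so that two pairs are uniformly transverse: $f_1k_\gamma P$ and $\eta_*$, and $f_2\xi_*$ and $k_\gamma'^{-1}P^-$. Then $\gamma_*^jf_1\gamma f_2\gamma_*^j\in\Gamma^+$ for a fixed large $j$.

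The semigroup $\Gamma^+$ is Zariski dense. Its Zariski closure is a group, and it contains $\gamma_*^j$ and $\gamma_*^j\gamma\gamma_*^j$ for large $j$ whenever $\gamma\xi_*$ is transverse to $\eta_*$.

Some finite subset $\mathcal S_*\subset\Gamma^+$ already generates a Zariski dense semigroup. Indeed, choose one containing a power of $\gamma_*$ whose Zariski closure has maximal dimension. The identity component of this closure is normal and contains a loxodromic element, so it is $G$.

Since $u\in\operatorname{int}\mathcal L$, we can choose $\zeta_1,\dots,\zeta_{\dim\mathfrak a}\in\Gamma^+$ whose Cartan projections project to the vertices of a simplex in $u^\perp$ containing an arbitrarily large ball about $0$. By (13), we may arrange that
$$\text{for each }w\in u^\perp,\text{ some }i\text{ satisfies }\langle a(\zeta_i,\eta),w\rangle\le-|w|\text{ for all }\eta\in O^-.\tag{14}$$
Add the $\zeta_i$ to $\mathcal S_*$. Let $v_i$ be the value of $a(\zeta_i,\cdot)$ at the fixed point of $\zeta_i$ in $O^-$. Then $\kappa(\zeta_i^\ell)=\ell v_i+O(1)$, and the projections of the $v_i$ also span a simplex with $0$ in its interior.

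Use the definition of $\psi_\Gamma$, the pigeonhole principle and the set $F$. Along a sequence of integers $\ell\to\infty$, we obtain sets $\mathcal S_\ell\subset\Gamma^+$ with
$$\log|\mathcal S_\ell|\ge\ell\psi_\Gamma(u)-o(\ell),$$
whose Cartan projections lie within $O(1)$ of a single vector $\ell u+o(\ell)$. For small $\varepsilon>0$ and a probability vector $(p_i)$, put
$$\mu=\Big(1-\frac1\ell\Big)\Big((1-\varepsilon)\operatorname{Unif}(\mathcal S_\ell)+\varepsilon\sum_ip_i\delta_{\zeta_i^\ell}\Big)+\frac1\ell\operatorname{Unif}(\mathcal S_*).$$
This measure satisfies the hypotheses of Theorem B.

Its Lyapunov vector $\lambda=\mathbb Ea(g_1,\eta)$ is continuous in $(p_i)$, since $\eta$ is a continuous function of the past. By (13), uniformly in $(p_i)$,
$$\lambda/\ell=(1-\varepsilon)u+\varepsilon\sum_ip_iv_i+o(1).$$
For large $\ell$, Brouwer's theorem gives $(p_i)$ for which the projection of $\lambda$ to $u^\perp$ vanishes. Then $\lambda=\ell(1+O(\varepsilon))u$.

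To estimate $h$, label each letter by the component of the mixture from which it was drawn. The label determines its Cartan projection up to $O(1)$, uniformly in $\ell$. Apply (13) to $g_1$, with $\eta=\eta_*$ and $k(\eta)xP=\gamma_n\xi_*$. The product $\gamma_n$ and the first label confine $g_1$ to a known translate of a fixed compact set. By discreteness there are at most $C$ choices for $g_1$.

Inductively, the product and all labels determine the word up to $C^n$ choices. Hence, for large $\ell$,
$$h\ge(1-1/\ell)(1-\varepsilon)\log|\mathcal S_\ell|-C\ge(1-2\varepsilon)\ell\psi_\Gamma(u).$$
Consequently
$$D_\Theta(h,\lambda)\ge D_\Theta\big((1-O(\varepsilon))\psi_\Gamma(u),\,u\big).\tag{15}$$

### 7.3. Returning to the ray

A typical path need not return to a bounded neighbourhood of the ray. We force it to return by changing a set of letters of density zero.

Fix $\eta=\eta_*$. Choose letters independently with law $\mu$, except in the windows $(2^j-\lfloor2^{3j/4}\rfloor,2^j]$, $j\ge5$. In a window, let $w$ be the projection of the current $a_{0,n}$ to $u^\perp$, and choose the next letter to be the first $\zeta_i$ satisfying (14). Such a step decreases $|w|$ by at least $1/2$ when $|w|$ is large, and otherwise keeps it bounded.

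By contraction, the last $i$ letters determine an increment of the cocycle up to $O(2^{-i})$. So over a stretch of $n$ independent letters, the sum of the increments differs from $n\lambda$ by $O(\sqrt n)$ in $L^2$. By Chebyshev and Borel–Cantelli, the deviation in the stretch preceding the $j$-th window is almost surely at most $2^{2j/3}$ for large $j$.

The windows are long enough to correct these deviations. Since $\lambda\in\mathbb R_+u$, the vectors $a_{0,2^j}$ stay within bounded distance of $\mathbb R_+u$.

Let $\xi$ be the point of $\bigcap_n\gamma_nO^+$, and write $k(\eta)x=kp$ with $k\in K$ and $p\in P$. The elements $e^{-tu}pe^{tu}$, $t\ge0$, are bounded. By (13), the points $\gamma_{2^j}o$ stay within bounded distance of the ray $ke^{tu}o$. So $\xi$ projects into $\Lambda_\Theta(u)$.

The windows have density zero, so the sequence is almost surely generic for the Bernoulli measure. The flags $\xi_n\in O^+$ depend continuously on the later letters. The flags $\eta_n\in O^-$ are determined up to $O(2^{-i})$ by the preceding $i$ letters. Thus $(g,\xi)$ is generic in the sense of §6.

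Finally, a cylinder probability is the product of the $\mu(g_i)$ over positions outside the windows. Almost surely this is $e^{-nH(\mu)+o(n)}$. Proposition 6.1 and (12) give
$$\dim_H\Lambda_\Theta(u)\ge D_\Theta(h,\lambda).$$
Letting $\varepsilon\to0$ in (15) proves part 1.

### 7.4. Conclusion

Let $s_0=\sup_{u\in\operatorname{int}\mathcal L}D_\Theta(\psi_\Gamma(u),u)$. Under the hypothesis of part 2, we have shown that
$$s_0\le\dim_H\Lambda_\Theta^{\rm con}\le s_\Theta(\Gamma).$$
Suppose $s_0<s'<s\le\dim\mathcal F_\Theta$. Then $\varphi_{s'}>\psi_\Gamma$ on $\operatorname{int}\mathcal L$. By concavity of $\psi_\Gamma$, we get $\varphi_{s'}\ge\psi_\Gamma$ on $\mathcal L$. The roots of $\Sigma_\Theta$ are positive on $\mathcal L\setminus\{0\}$, so $\varphi_s>\psi_\Gamma$ there.

By the definition of $\psi_\Gamma$, each direction of $\mathcal L$ has a conical neighbourhood over which $\sum e^{-\varphi_s(\kappa(\gamma))}$ converges. By compactness the whole series converges. Hence $s_\Theta(\Gamma)\le s_0$, which proves Theorem A. ∎

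*Proof of the Corollary.* For (a), the Anosov condition says that $\alpha(\kappa(\gamma))\ge c|\gamma|-C$ for $\alpha\in\Theta$, where $|\gamma|$ is word length. So these roots are positive on $\mathcal L\setminus\{0\}$. The projection to any simple factor meeting $\Theta$ has discrete image and finite kernel. This kernel is normal in $G$ by Zariski density, hence trivial.

Discard the other factors, which affect neither $\mathcal F_\Theta$ nor $\varphi_s$. Every limit point of an Anosov group is conical [KLP], so part 2 applies.

For (b), discreteness in the $i$-th factor gives $\psi_\Gamma(u)\le(n_i-1)u_i$ for each $i$. Hence $D_\Pi(\psi_\Gamma(u),u)=\psi_\Gamma(u)/\min_iu_i$, and part 1 applies. ∎

## References

[AMS] H. Abels, G. Margulis, G. Soifer, *Semigroups containing proximal linear maps*, Israel J. Math. 91 (1995).

[B] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).

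[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BQ1] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[BQ2] Y. Benoist, J.-F. Quint, *Central limit theorem for linear groups*, Ann. Probab. 44 (2016).

[DKO] S. Dey, D. M. Kim, H. Oh, *Ahlfors regularity of Patterson–Sullivan measures of Anosov groups and applications*, arXiv:2401.12398.

[Du] L. Dufloux, *Hausdorff dimension of limit sets*, arXiv:1605.02098.

[EK] M. Einsiedler, A. Katok, *Invariant measures on G/Γ for split simple Lie groups*, Comm. Pure Appl. Math. 56 (2003).

[GR] Y. Guivarc'h, A. Raugi, *Actions of large semigroups and random walks on isometric extensions of boundaries*, Ann. Sci. École Norm. Sup. 40 (2007).

[HS] M. Hochman, B. Solomyak, *On the dimension of Furstenberg measure for SL₂(ℝ) random matrix products*, arXiv:1610.02641.

[JLPX] Y. Jiao, J. Li, W. Pan, D. Xu, *On the dimension of limit sets on ℙ(ℝ³) via stationary measures: variational principles and applications*, arXiv:2311.10262.

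[KLP] M. Kapovich, B. Leeb, J. Porti, *Anosov subgroups: dynamical and geometric characterizations*, Eur. J. Math. 3 (2017).

[KMO] D. M. Kim, Y. Minsky, H. Oh, *Hausdorff dimension of directional limit sets for self-joinings of hyperbolic manifolds*, arXiv:2302.11100.

[KV] V. Kaimanovich, A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).

[LL] F. Ledrappier, P. Lessa, *Exact dimension of Furstenberg measures*, arXiv:2105.11712.

[LPX] J. Li, W. Pan, D. Xu, *On the dimension of limit sets on ℙ(ℝ³) via stationary measures: the theory and applications*, arXiv:2311.10265.

[LPZ] J. Li, W. Pan, Z. Zhang, *Dimension of affine iterated function systems on ℝᵈ*, arXiv:2610.15485.

[PSW1] M. B. Pozzetti, A. Sambarino, A. Wienhard, *Conformality for a robust class of non-conformal attractors*, J. Reine Angew. Math. 774 (2021).

[PSW2] M. B. Pozzetti, A. Sambarino, A. Wienhard, *Anosov representations with Lipschitz limit set*, Geom. Topol. 27 (2023).

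[Q] J.-F. Quint, *Divergence exponentielle des sous-groupes discrets en rang supérieur*, Comment. Math. Helv. 77 (2002).

[Rag] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[Rap] A. Rapaport, *Exact dimensionality and Ledrappier–Young formula for the Furstenberg measure*, Trans. Amer. Math. Soc. 374 (2021).

[RR] A. Rapaport, H. Ren, *Dimension of Furstenberg measures on ℂℙ¹*, arXiv:2511.00729.

[Sch] K. Schmidt, *Cocycles on Ergodic Transformation Groups*, Macmillan, 1977.

[St] G. Stamatiou, *The critical exponent of the Falconer functional for Anosov representations*, arXiv:2608.17912.

[Y] Z. Yao, *Hausdorff dimension of Anosov subgroups' limit sets with special self-affine complexity*, arXiv:2604.18365.
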